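\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tI}{\widetilde{I}}
\newcommand{\tU}{\widetilde{U}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{innerhyp}{Hypothesis}
\newenvironment{hyp}[1]{\renewcommand\theinnerhyp{#1}\innerhyp}{\endinnerhyp}
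\numberwithin{equation}{section}

\begin{document}
\title{Nonlinear rough paths in H\"older media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much spatial regularity a random field $W$ needs for the equation $dY=W(dt,Y)$ to have a meaning path by path. For It\^o equations, we build a nonlinear rough path from finitely many Picard iterates whenever the diffusion coefficient is bounded and H\"older continuous of order $\lambda>\frac12$. The adapted solutions of the resulting deterministic equation are exactly the It\^o solutions. We deduce that the uniqueness theorems of It\^o and, for $\lambda>\frac12$, of Yamada and Watanabe hold path by path. Next, for homogeneous fractional Brownian fields with Hurst parameter $H>\frac12$, we replace Young's condition $H(1+\lambda)>1$ by $H(1+2\lambda)>1$. Finally, we show that neither threshold can be lowered.
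\end{abstract}

\section{Introduction}\label{s.1}

Let $W:[0,1]\times\R^d\to\R^d$ be H\"older continuous of order $\tau$ in time and $\lambda$ in space. A particle carried by the medium $W$ follows the equation
\begin{equation}\label{e.intro}
Y_t=x+\int_0^tW(dr,Y_r).
\end{equation}
Hu and L\^e \cite{HL} (see also Catellier and Gubinelli \cite{CG}) solved it by Young's method when $\tau(1+\lambda)>1$. To reach $\tau\in(\frac13,\frac12]$, Nualart and Xia \cite{NX} adapted the ideas of Lyons \cite{Ly} and Gubinelli \cite{Gu}, and supplemented $W$ with the double integral
\[
\mathbb W_{s,t}(x,y)=\int_s^tDW(dr,y)W_{s,r}(x).
\]
A related construction is due to Bailleul and Riedel \cite{BR}. The gain in time is paid for in space. In \cite{NX}, two derivatives of $W$ are used to define the integral, and three to solve the equation.

The main example is $W(t,x)=\int_0^t\sigma(r,x)dB_r$, with $B$ a Brownian motion. After adding a drift, \eqref{e.intro} becomes the It\^o equation
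\begin{equation}\label{e.ito}
dX_t=b(t,X_t)dt+\sigma(t,X_t)dB_t.
\end{equation}
To our knowledge, the weakest general condition under which \eqref{e.ito} has been given a deterministic meaning is Davie's condition $\sigma\in C^{1+\epsilon}$ \cite{Da08}, which is again $\tau(1+\lambda)>1$. Accordingly, the results on path-by-path uniqueness in the sense of \cite{Da07} for general multiplicative noise assume more than one derivative of $\sigma$; see Davie \cite{Da08,Da11}, Brault and Lejay \cite{BL3}, Dareiotis and Gerencs\'er \cite{DG}, and Hao and L\^e \cite{HaL}. This leaves out It\^o's Lipschitz coefficients, the coefficients of Yamada and Watanabe \cite{YW}, and the non-smooth Brownian fields of Le Jan and Raimond \cite{LR}. Pathwise constructions of the It\^o integral, such as \cite{Ka}, do not fill the gap, because they treat one adapted integrand at a time. For fractional noise, probabilistic arguments have lowered the regularity needed for uniqueness \cite{MM,MP}, but the equation is still defined under the deterministic condition. Some coefficients of a special form are treated beyond it in \cite{LNT}.

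We show that for the two basic classes of random media the right condition is
\begin{equation}\label{e.main}
H(1+2\lambda)>1,
\end{equation}
where $H\geq\frac12$ is the Hurst parameter in time. Thus the medium needs exactly half of the spatial regularity required by the deterministic theory, and it needs no derivative. Our results are the following.
\begin{enumerate}[(a)]
\item If $\sigma$ is bounded and $\lambda$-H\"older in space with $\lambda>\frac12$, then \eqref{e.ito} is almost surely a deterministic equation. Outside one null set, it has a nonempty compact set of solutions for every initial condition and every bounded continuous drift. Its adapted solutions are exactly the It\^o solutions (Theorems \ref{t.rde} and \ref{t.bm}). Neither ellipticity nor regularity in time is assumed.
\item Path-by-path uniqueness holds for Lipschitz coefficients. In dimension one it holds whenever $\lambda>\frac12$ and pathwise uniqueness holds (Theorem \ref{t.uniq}).
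\item The same deterministic theory applies to nondegenerate, spatially homogeneous fractional Brownian fields with $H>\frac12$ under \eqref{e.main}. It is the limit of the Young theory for the mollified fields (Theorem \ref{t.fbm}).
\item Pathwise a priori bounds fail if $H>\frac12$ and $H(1+2\lambda)<1$. For It\^o equations they fail already at $\lambda=\frac12$ (Theorems \ref{t.opt1} and \ref{t.opt2}). These two statements do not refer to our notion of solution.
\end{enumerate}

The exponent $\frac12$ can be guessed as follows. Two solutions of $dX=\sigma(X)dB$ with the same starting point may separate. Their distance $\ell$ after a time $h$ should satisfy $\ell\lesssim h^{1/2}\ell^\lambda$, that is, $\ell\lesssim h^{1/(2-2\lambda)}$. This is $o(h)$ precisely when $\lambda>\frac12$. In that case all solutions share one local expansion with a negligible error. The expansion cannot be a Taylor polynomial, so we replace $W+\mathbb W$ by a Picard iterate,
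\[
P^0=0,\qquad P^{n+1}_{s,t}(x)=\int_s^tW\big(dr,x+P^n_{s,r}(x)\big).
\]
The number of iterations that we use grows as $\lambda\downarrow\frac12$. For fractional fields there is no It\^o integral with which to iterate. There we split $W$ into independent frequency bands, and integrate each band along the path produced by the coarser ones.

After two lemmas in Section \ref{s.2}, we define nonlinear rough paths and their integrals in Section \ref{s.3}, and we give a moment criterion for constructing them. Section \ref{s.4} solves the deterministic equation. That part is a variant, with growth at infinity, of Davie's method \cite{Da08} and of the theory of almost flows of Brault and Lejay \cite{BL1,BL3}. What is new is that H\"older media carry such objects. We prove this for Brownian media in Section \ref{s.5}, and for fractional media in Section \ref{s.6}. Section \ref{s.7} contains the counterexamples. We do not treat $H<\frac12$, nor the borderline case of \eqref{e.main} for $H>\frac12$.

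\section{Preliminaries}\label{s.2}

We work on $[0,1]$; the deterministic statements hold equally on any subinterval. We write $\Delta=\{(s,t):0\le s\le t\le1\}$ and $Y_{s,t}=Y_t-Y_s$. A function $w\geq0$ of ordered pairs of times is superadditive if $w(s,u)+w(u,t)\le w(s,t)$. The norm of $L^m(\Omega)$ is $\|\cdot\|_m$, where $m\geq2$ is arbitrary. Constants $C$ may depend on $m$ and on the hypotheses, but not on times, points or frequencies. Constants $c$ do not depend on $m$ either. We write $O_m(a)$ for a random variable whose $L^m$ norm is at most $Ca$.

We use the sewing lemma in the following form.

\begin{lemma}[Young \cite{Yo}, Lyons \cite{Ly}]\label{l.sew}
Let $\kappa>0$, let $\mathbb T\subset[0,1]$, and let $w$ be superadditive on $\mathbb T$. Suppose that $|A_{s,t}-A_{s,u}-A_{u,t}|\le(t-s)^\kappa w(s,t)$ for all $s<u<t$ in $\mathbb T$. Then, for every partition $\pi\subset\mathbb T$ of $[s,t]$,
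\[
\Big|\sum_{[u,v]\in\pi}A_{u,v}-A_{s,t}\Big|\le k_\kappa(t-s)^\kappa w(s,t),\qquad k_\kappa=\sum_{n\geq1}(2/n)^{1+\kappa}.
\]
If $\mathbb T$ is an interval, the sums converge as $|\pi|\to0$.
\end{lemma}

Indeed, $((t-s)^\kappa w(s,t))^{1/(1+\kappa)}$ is superadditive, so Young's argument of removing one point at a time applies.

The next lemma turns moment bounds into almost sure bounds. Let $\mathcal Z$ be the set of $z=(s,u,t,x,y)$ with $0\le s\le u\le t\le1$, $h(z):=t-s>0$ and $x,y\in\R^d$.

\begin{lemma}\label{l.kol}
Let $\Gamma$ be a continuous random field on $\mathcal Z$. Suppose that there are $n,a>0$ such that, for all $m$ and all $|z-z'|\le1$,
\[
\|\Gamma(z)\|_m\le C_m,\qquad \|\Gamma(z)-\Gamma(z')\|_m\le C_m\big(h(z)\wedge h(z')\big)^{-n}|z-z'|^a.
\]
Then, for every $\epsilon>0$, the moments of $\sup_zh(z)^\epsilon(1+|x|+|y|)^{-\epsilon}|\Gamma(z)|$ are bounded in terms of $d,n,a,\epsilon$ and the constants $C_m$.
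\end{lemma}

\begin{proof}
Choose $\theta\in(0,1)$ with $n\theta<\epsilon$, and $m$ with $ma\theta>2d+3$ and $m\epsilon>2d$. For $k\geq1$ and a unit lattice cube $Q\subset\R^{2d}$, let $\mathcal Z_{k,Q}=\{h(z)\geq2^{-k},\ (x,y)\in Q\}$. On this set the two assumptions give $\|\Gamma(z)-\Gamma(z')\|_m\le2C_m2^{kn\theta}|z-z'|^{a\theta}$. By Kolmogorov's theorem, $\|\sup_{\mathcal Z_{k,Q}}|\Gamma|\|_m\le C2^{kn\theta}$. Multiply by $2^{-k\epsilon}(1+\mathrm{dist}(0,Q))^{-\epsilon}$, and sum the $m$-th powers over $k$ and $Q$.
\end{proof}

\section{Nonlinear rough integrals}\label{s.3}

\subsection{Definitions}

We replace Chen's relation by an inequality in which no derivative appears.

\begin{definition}\label{d.nrp}
Let $\kappa\in(0,1]$, and let $\bW:\Delta\times\R^d\to\R^d$ be continuous. Denote by $[\bW]_R$ the smallest $K$ such that, for all $s\le u\le t$ and $|x|,|y|\le R$,
\begin{align}
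|\bW_{s,t}(x)|&\le K(t-s)^\kappa,\label{e.size}\\
|\bW_{s,t}(x)-\bW_{s,u}(x)-\bW_{u,t}(y)|&\le K(t-s)^\kappa\big(|y-x-\bW_{s,u}(x)|+t-s\big).\label{e.chen}
\end{align}
We call $\bW$ a nonlinear rough path, and write $\bW\in\C^\kappa$, if
\[
[\bW]:=\sup_{R\geq1}R^{-\kappa/2}[\bW]_R<\infty.
\]
\end{definition}

\begin{remark}
A field with global H\"older bounds and $\tau(1+\lambda)>1$ gives the example $\bW_{s,t}(x)=W_{s,t}(x)$, with $\kappa=\tau(1+\lambda)-1$. A $\tau$-H\"older nonlinear rough path in the sense of \cite{NX}, with two spatial derivatives and growth indices zero, gives the example $\bW_{s,t}(x)=W_{s,t}(x)+\mathbb W_{s,t}(x,x)$, with $\kappa=3\tau-1$. In that case \eqref{e.chen} follows from Chen's relation and Taylor's formula.
\end{remark}

\begin{definition}
A continuous path $Y$ is controlled by $\bW$ if the remainder $R^Y_{s,t}=Y_{s,t}-\bW_{s,t}(Y_s)$ satisfies $|R^Y_{s,t}|\le w(s,t)$ for some finite superadditive function $w$.
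\end{definition}

\begin{proposition}\label{p.int}
Let $\bW\in\C^\kappa$, and let $Y$ be controlled by $\bW$ with $\|Y\|_\infty\le R$. Then the limit
\[
\int_s^t\bW(dr,Y_r):=\lim_{|\pi|\to0}\sum_{[u,v]\in\pi}\bW_{u,v}(Y_u)
\]
over partitions of $[s,t]$ exists, and
\begin{equation}\label{e.int}
\Big|\int_s^t\bW(dr,Y_r)-\bW_{s,t}(Y_s)\Big|\le k_\kappa[\bW]_R(t-s)^\kappa\big(w(s,t)+t-s\big).
\end{equation}
\end{proposition}

\begin{proof}
Apply \eqref{e.chen} with $x=Y_s$ and $y=Y_u$, and then Lemma \ref{l.sew} with $A_{s,t}=\bW_{s,t}(Y_s)$.
\end{proof}

We call two functions on $\Delta\times\R^d$ \emph{equivalent} if, for some $\epsilon>0$, they differ by $O((t-s)^{1+\epsilon})$ locally uniformly in $x$. Equivalent functions have the same controlled paths and the same integrals.

\subsection{A moment criterion}

\begin{proposition}\label{p.crit}
Let $\gamma\in(0,1]$, and let $F$ be a random field on $\Delta\times\R^d$ with $F_{s,s}=0$. Assume the following for every $m$.
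\begin{enumerate}[\rm({K}1)]
\item If $\delta=|s-s'|+|t-t'|+|x-x'|\le1$, then $\|F_{s,t}(x)-F_{s',t'}(x')\|_m\le C_m\delta^\gamma$.
\item If $s\le u\le t$, $x,y\in\R^d$ and $\rho\geq t-s$, then
\[
\big\|\one_{\{|y-x-F_{s,u}(x)|\le\rho\}}\big(F_{s,t}(x)-F_{s,u}(x)-F_{u,t}(y)\big)\big\|_m\le C_m(t-s)^\gamma\rho.
\]
\end{enumerate}
Then $F$ has a version $\bW\in\C^{\gamma/4}$. The moments of $[\bW]$ are bounded in terms of $d$, $\gamma$ and the constants $C_m$.
\end{proposition}

\begin{proof}
Write $h=t-s$. By (K1), $F$ has a continuous version $\bW$, and $\bW_{s,t}(x)=O_m(h^\gamma)$. Put $q=|y-x-\bW_{s,u}(x)|$ and
\[
\Gamma(z)=\frac{|\bW_{s,t}(x)-\bW_{s,u}(x)-\bW_{u,t}(y)|}{h^{\gamma/2}(q+h)}.
\]
We use (K2) on $\{q\le h\}$, and on each event $\{2^kh<q\le2^{k+1}h\}$ with $k\geq0$ and $2^kh\le1$. On $\{q>1\}$ we use that the numerator is $O_m(h^\gamma)$. This gives $\|\Gamma(z)\|_m\le Ch^{\gamma/2}(1+|\log h|)\le C$. The second assumption of Lemma \ref{l.kol} follows from (K1), because the denominator is at least $h^2$. That lemma with $\epsilon=\gamma/8$ yields \eqref{e.chen} with the required growth in $R$. Applied to $h^{-\gamma/2}|\bW_{s,t}(x)|$, it yields \eqref{e.size}.
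\end{proof}

\begin{remark}\label{r.eq}
\begin{enumerate}[(i)]
\item If two continuous fields satisfy (K1) and differ by $O_m((t-s)^{1+\epsilon})$ for all $m$, they are almost surely equivalent. This follows from Lemma \ref{l.kol}.
\item If continuous fields $\bW^n$ and $\bW$ satisfy (K1) with the same constants, and $\bW^n\to\bW$ in probability at each point, then the convergence is locally uniform in probability. This follows from Kolmogorov's theorem.
\end{enumerate}
\end{remark}

\section{Rough differential equations}\label{s.4}

From now on, $b:[0,1]\times\R^d\to\R^d$ is bounded, Borel, and continuous in the space variable.

\begin{definition}
Let $\bW\in\C^\kappa$. We denote by $\cS_{s,x}(\bW)$ the set of paths $Y$ on $[s,1]$ that are controlled by $\bW$ and satisfy
\begin{equation}\label{e.rde}
Y_t=x+\int_s^tb(r,Y_r)dr+\int_s^t\bW(dr,Y_r),\qquad t\in[s,1].
\end{equation}
\end{definition}

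\subsection{A priori estimates}

Let $\pi=(t_0<\dots<t_n)$ and $Y:\pi\to\R^d$. For $s\le t$ in $\pi$, put
\[
E_{s,t}=\sum_{s\le t_k<t}R^Y_{t_k,t_{k+1}},\qquad v(s,t)=\sum_{s\le t_k<t}|R^Y_{t_k,t_{k+1}}|.
\]

\begin{lemma}\label{l.apr}
For every $L\geq1$ there are $R,K,h_0>0$, depending only on $L$ and $\kappa$, with the following property. If $[\bW]$, $|Y_{t_0}|$ and $v(t_0,t_n)$ are at most $L$, and $|\pi|\le h_0/2$, then $\max_\pi|Y|\le R$. Moreover, for $s\le t$ in $\pi$ with $t-s\le h_0$,
\begin{equation}\label{e.apr}
|R^Y_{s,t}-E_{s,t}|\le2k_\kappa K(t-s)^\kappa\big(v(s,t)+t-s\big).
\end{equation}
\end{lemma}

\begin{proof}
For $R\geq L$ to be chosen, let $K=LR^{\kappa/2}$ and $h_0=(2k_\kappa K)^{-1/\kappa}$. Let $w(s,t)$ be the maximum of $\sum_{[u,u']\in\pi'}|R^Y_{u,u'}|$ over the partitions $\pi'\subset\pi$ of $[s,t]$. This function is finite and superadditive.

Suppose that $t-s\le h_0$ and that $|Y|\le R$ on $\pi\cap[s,t)$. By \eqref{e.chen} and Lemma \ref{l.sew},
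\[
|R^Y_{s,t}-E_{s,t}|\le k_\kappa K(t-s)^\kappa\big(w(s,t)+t-s\big)\le\tfrac12\big(w(s,t)+t-s\big).
\]
The same holds on subintervals. Summing over $\pi'$ gives $w\le v+\frac12(w+t-s)$, that is, $w+t-s\le2(v+t-s)$. This proves \eqref{e.apr} for such $s,t$. It also gives $|Y_{s,t}|\le1+2(v(s,t)+t-s)$.

Now suppose that $t$ is the first point of $\pi$ with $|Y_t|>R$. Cut $[t_0,t]$ at points of $\pi$ into at most $2/h_0+1$ intervals of length at most $h_0$. The last bound gives $R<3L+3+2/h_0$. Since $1/h_0$ is a constant times $R^{1/2}$, this is impossible for large $R$.
\end{proof}

\subsection{Existence and stability}

We extend a function $Y$ on a partition $\pi$ to a right-continuous step function. Paths are taken to be constant before their starting time. The \emph{defect} of $Y$ on $\pi$ is
\[
\sum_{[u,t]\in\pi}\Big|Y_{u,t}-\bW_{u,t}(Y_u)-\int_u^tb(r,Y_u)dr\Big|.
\]

\begin{theorem}\label{t.rde}
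Let $\bW\in\C^\kappa$.
\begin{enumerate}[(i)]
\item The set $\cS_{s,x}(\bW)$ is nonempty and compact for the uniform norm. There is a constant $C$, depending only on $\kappa$ and on upper bounds for $|x|$, $\|b\|_\infty$ and $[\bW]$, such that all its elements satisfy $\|Y\|_\infty\le C$ and
\begin{equation}\label{e.davie}
\Big|Y_{u,t}-\bW_{u,t}(Y_u)-\int_u^tb(r,Y_r)dr\Big|\le C(t-u)^{1+\kappa}.
\end{equation}
\item Let $\bW^n\to\bW$ locally uniformly with $\sup_n[\bW^n]<\infty$, and let $(s_n,x_n)\to(s,x)$. Suppose that $Y^n\in\cS_{s_n,x_n}(\bW^n)$. Alternatively, suppose that $Y^n$ is defined on a partition $\pi_n$ of $[s_n,1]$, that $Y^n_{s_n}=x_n$, and that $|\pi_n|$ and the defect of $Y^n$ with respect to $\bW^n$ tend to zero. Then a subsequence of $Y^n$ converges uniformly to an element of $\cS_{s,x}(\bW)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We start with the second case of (ii). For $u\le t$ in $\pi_n$ we have, uniformly,
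\[
v(u,t)\le\|b\|_\infty(t-u)+o(1),\qquad E_{u,t}=\int_u^tb(r,Y^n_r)dr+o(1).
\]
By Lemma \ref{l.apr}, for large $n$ the paths $Y^n$ are uniformly bounded and $|Y^n_{u,t}|\le C(t-u)^\kappa+o(1)$. By the Arzel\`a--Ascoli argument, a subsequence converges uniformly to a continuous path $Y$. Passing to the limit in \eqref{e.apr} gives \eqref{e.davie} for $t-u<h_0$. All terms are bounded, so \eqref{e.davie} holds for all $u\le t$ with a larger constant. Hence $Y$ is controlled, and summing \eqref{e.davie} over partitions gives \eqref{e.rde}.

On every partition, a function with zero defect can be defined recursively. Therefore $\cS_{s,x}(\bW)$ is nonempty. By \eqref{e.int} and dominated convergence, the defect of a solution tends to zero as $|\pi|\to0$. So every solution is a limit of the type just considered, and it satisfies the bounds in (i). For the same reason, the first case of (ii) follows from the second by restriction to fine partitions. Compactness is a special case of (ii).
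\end{proof}

In particular, a continuous path is a solution if and only if its defect tends to zero along some sequence of partitions with vanishing mesh. It follows that solutions on adjacent intervals can be concatenated.

\begin{corollary}\label{c.stab}
Let $\bW^n$ and $\bW$ be given by Proposition \ref{p.crit} with the same constants, and let $\bW^n\to\bW$ in probability at each point. If $Y^n\in\cS_{s,x}(\bW^n)$ are random paths, then $\mathrm{dist}(Y^n,\cS_{s,x}(\bW))\to0$ in probability.
\end{corollary}

\begin{proof}
By Theorem \ref{t.rde} (ii), the distance is lower semicontinuous in $(Y,\bW)$ on each closed set $\{[\bW]\le L\}$, so it is measurable. By Remark \ref{r.eq}, every subsequence has a further subsequence along which $\bW^n\to\bW$ locally uniformly, almost surely. Along it, $\one_{\{[\bW^n]\le L\}}\mathrm{dist}(Y^n,\cS_{s,x}(\bW))\to0$ by Theorem \ref{t.rde} (ii). Finally, $\PP([\bW^n]>L)\le C/L$.
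\end{proof}

\section{Brownian media}\label{s.5}

\subsection{Comparison with It\^o's theory}

Let $B=(B^k)$ be a finite or countable family of independent Brownian motions for a filtration $(\cF_t)$ satisfying the usual conditions. The filtration may be larger than that of $B$, so weak solutions are included.

\begin{hyp}{(H1)}\label{h1}
The function $\sigma:[0,1]\times\R^d\to\ell^2(\R^d)$ is Borel. There are $K>0$ and $\lambda\in(\frac12,1]$ such that $|\sigma|\le K$ and $|\sigma(t,x)-\sigma(t,y)|\le K|x-y|^\lambda$.
\end{hyp}

Put $\eta=\lambda-\frac12$ and $N=1+\lceil1/(2\eta)\rceil$, and define
\begin{equation}\label{e.pic}
P^0=0,\qquad P^{n+1}_{s,t}(x)=\int_s^t\sigma\big(r,x+P^n_{s,r}(x)\big)dB_r.
\end{equation}

\begin{theorem}\label{t.bm}
Assume Hypothesis \ref{h1}.
\begin{enumerate}[(i)]
\item The field $P^N$ has a version $\bW\in\C^\kappa$, where $\kappa>0$ depends only on $\lambda$. It is a function of $B$, and $[\bW]$ has moments of all orders.
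\item A continuous adapted process $X$ on $[s,1]$ with $X_s=x$ solves the It\^o equation \eqref{e.ito} if and only if $X\in\cS_{s,x}(\bW)$ almost surely.
\item Let $\sigma_n\to\sigma$ uniformly, with the same $K$ and $\lambda$. If $X^n$ solves \eqref{e.ito} with $\sigma_n$ in place of $\sigma$, and $X^n_s=x$, then $\mathrm{dist}(X^n,\cS_{s,x}(\bW))\to0$ in probability.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $a^\lambda\le h^{\lambda-1}(a+h)$ for $a\geq0$ and $h>0$. Let $U,\tU$ be continuous adapted processes, $A\in\cF_u$ and $t-u\le h\le1$. The Burkholder--Davis--Gundy inequality then gives
\begin{equation}\label{e.bdg}
\Big\|\one_A\int_u^t\big(\sigma(r,U_r)-\sigma(r,\tU_r)\big)dB_r\Big\|_m\le Ch^\eta\Big(h+\sup_{u\le r\le t}\|\one_A(U_r-\tU_r)\|_m\Big).
\end{equation}

(i) We check the assumptions of Proposition \ref{p.crit}. If $P^n$ satisfies (K1) with an exponent $a\le\frac12$, then $P^{n+1}$ satisfies it with exponent $\lambda a$. Indeed, changing the limits of integration costs $C\delta^{1/2}$, and changing the integrand costs $C(\delta+\delta^a)^\lambda$. So every $P^n$ satisfies (K1), and we take continuous versions.

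Let $h=t-s$. By \eqref{e.bdg} and induction, $P^{n+1}_{s,r}(x)-P^n_{s,r}(x)=O_m(h^{1/2+n\eta}+h)$ for $r\in[s,t]$. For $n=N-1$ this is $O_m(h)$. One more use of \eqref{e.bdg} gives
\begin{equation}\label{e.almost}
P^N_{s,r}(x)=\int_s^r\sigma\big(v,x+P^N_{s,v}(x)\big)dB_v+O_m(h^{1+\eta}).
\end{equation}
The same holds for $P^N_{u,r}(y)$ when $s\le u\le r\le t$. Let $\rho\geq h$ and
\[
A=\{|y-x-P^N_{s,u}(x)|\le\rho\},\qquad D=\sup_{u\le r\le t}\big\|\one_A\big(P^N_{s,r}(x)-P^N_{s,u}(x)-P^N_{u,r}(y)\big)\big\|_m.
\]
Since $\sigma$ is bounded, $D\le C$. By \eqref{e.almost} and \eqref{e.bdg}, $D\le C_1h^\eta(\rho+D)$. If $C_1h^\eta\le\frac12$, this gives $D\le2C_1h^\eta\rho$. Otherwise $h$ and $\rho$ are bounded below, and $D\le Ch^\eta\rho$ holds trivially. This proves (K2).

(ii) The recursion \eqref{e.pic} started at time $u$ remains true when $x$ is replaced by an $\cF_u$-measurable random variable. This is clear for variables with countably many values, and the general case follows by continuity.

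Suppose that $X$ solves \eqref{e.ito}. Let $h=t-u$ and $d_n=\sup_{u\le r\le t}\|X_{u,r}-P^n_{u,r}(X_u)\|_2$. Then $d_0\le Ch^{1/2}$, and \eqref{e.bdg} gives $d_{n+1}\le Ch^\eta d_n+Ch$. Hence $d_{N-1}\le Ch$, and by \eqref{e.bdg} again,
\[
\Big\|X_{u,t}-\bW_{u,t}(X_u)-\int_u^tb(r,X_r)dr\Big\|_2\le Ch^{1+\eta}.
\]
Over the partition of $[s,1]$ into $2^n$ equal intervals, the sum of the absolute values of these errors has expectation $O(2^{-n\eta})$. So the defect of $X$ tends to zero almost surely, and $X\in\cS_{s,x}(\bW)$.

Conversely, let $X$ be any continuous adapted process, and let $\pi$ be a deterministic partition of $[s,t]$. Then
\[
\sum_{[u,v]\in\pi}\bW_{u,v}(X_u)=\int_s^t\sigma(r,X^\pi_r)dB_r,\qquad X^\pi_r=X_u+P^{N-1}_{u,r}(X_u)\ \text{ for }r\in[u,v).
\]
As $|\pi|\to0$, $X^\pi_r\to X_r$ in probability for each $r$. So the sums converge in $L^2$ to $\int_s^t\sigma(r,X_r)dB_r$. If $X\in\cS_{s,x}(\bW)$, they also converge to the rough integral, and \eqref{e.rde} becomes \eqref{e.ito}.

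(iii) By induction, the Picard iterates of $\sigma_n$ converge in $L^2$ to those of $\sigma$. Apply (ii) and Corollary \ref{c.stab}.
\end{proof}

\begin{remark}
The null set in (i) depends on $\sigma$, but not on $b$, $s$ or $x$. Suppose that $B$ is finite dimensional, and that $\sigma\in C_b^{1+\epsilon}$ does not depend on time, where $\epsilon\in(0,1)$. Taylor's formula gives
\[
\bW_{s,t}(x)=\sigma(x)B_{s,t}+(D\sigma\,\sigma)(x)\int_s^tB_{s,r}\otimes dB_r+O_m\big((t-s)^{1+\epsilon/2}\big).
\]
By Remark \ref{r.eq} and \eqref{e.davie}, our solutions are then those of Davie \cite{Da08}.
\end{remark}

\subsection{Path-by-path uniqueness}

The elements of $\cS_{s,x}(\bW)$ need not be adapted, so the classical uniqueness theorems do not apply to them. For singular drifts, pathwise uniqueness does not imply path-by-path uniqueness \cite{SW}. In part (i) below we compare a solution with the stochastic flow, as in \cite{Da08,Sh}. Part (ii) uses extremal solutions, as in the theory of scalar ordinary differential equations.

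\begin{theorem}\label{t.uniq}
Assume Hypothesis \ref{h1}.
\begin{enumerate}[(i)]
\item Suppose that $\sigma$ and $b$ are Lipschitz in space, uniformly in time. Then, almost surely, $\cS_{s,x}(\bW)$ has exactly one element for every $(s,x)$.
\item Let $d=1$. If pathwise uniqueness holds for \eqref{e.ito} started from $(s,x)$, then $\cS_{s,x}(\bW)$ almost surely has exactly one element. If it holds for all initial data, then almost surely, for every $s$, the set $\cS_{s,x}(\bW)$ has exactly one element for all but countably many $x$.
\end{enumerate}
\end{theorem}

By the theorem of Yamada and Watanabe \cite{YW}, (ii) applies whenever $b$ is Lipschitz in space, uniformly in time. Their proof uses only the bound $|\sigma(t,x)-\sigma(t,y)|^2\le C|x-y|$, so the number of Brownian motions plays no role.

\begin{proof}
(i) We use the following facts from Kunita \cite[Chapter 4]{Ku}. The It\^o solutions have a version $\Phi_{s,t}(x)$ that is continuous in $(s,t,x)$ and satisfies $\Phi_{u,t}\circ\Phi_{s,u}=\Phi_{s,t}$. For every $\epsilon>0$, it is locally $(1-\epsilon)$-H\"older in $x$, uniformly in $(s,t)$.

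By Theorem \ref{t.bm}, almost surely $\Phi_{s,\cdot}(x)\in\cS_{s,x}(\bW)$ for all rational $(s,x)$. By Theorem \ref{t.rde} (ii), this extends to all $(s,x)$. Fix such a realization, and let $Y\in\cS_{s,x}(\bW)$. Subtract the estimates \eqref{e.davie} for $Y$ and for $\Phi_{u,\cdot}(Y_u)$. Since $b$ is bounded, we first get $|Y_t-\Phi_{u,t}(Y_u)|\le C(t-u)$. Since $b$ is Lipschitz, this improves to $C(t-u)^{1+\kappa}$. Therefore, for $s\le u\le t\le T\le1$,
\[
|\Phi_{t,T}(Y_t)-\Phi_{u,T}(Y_u)|=|\Phi_{t,T}(Y_t)-\Phi_{t,T}(\Phi_{u,t}(Y_u))|\le C(t-u)^{(1+\kappa)(1-\epsilon)}.
\]
For small $\epsilon$ the exponent exceeds one. So $t\mapsto\Phi_{t,T}(Y_t)$ is constant, and $Y_T=\Phi_{s,T}(x)$.

(ii) Let $Y,Z$ be solutions on $[s,1]$ with $Y_s\geq Z_s$. The set $\{Z>Y\}$ is a countable union of intervals. Replacing $Y$ by $Z$ on finitely many of them gives a solution, by concatenation. These solutions converge uniformly to $Y\vee Z$, which is therefore a solution. The same holds for $Y\wedge Z$. Thus $\cS_{s,x}(\bW)$ is a compact lattice, and it has a largest element $Y^+$ and a smallest element $Y^-$.

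Every solution on $[s,t]$ can be continued to $[s,1]$. So $Y^+_t$ is the largest endpoint of a solution on $[s,t]$, and it depends only on the restriction of $\bW$ to times in $[s,t]$. By Theorem \ref{t.rde} (ii) on that interval, the dependence is upper semicontinuous on each set $\{[\bW]\le L\}$. Hence $Y^+$ is adapted, and similarly so is $Y^-$. By Theorem \ref{t.bm} (ii), both solve \eqref{e.ito}. Pathwise uniqueness gives $Y^+=Y^-$.

For the last claim, fix a realization with uniqueness from all rational initial data. Let $s<1$, $x<y$, $Y\in\cS_{s,x}(\bW)$ and $Z\in\cS_{s,y}(\bW)$. Choose rational $u>s$ and $z$ such that $Y<Z$ on $[s,u]$ and $Y_u<z<Z_u$. Let $X$ be the solution from $(u,z)$. Then $Y\vee X$ and $Z\wedge X$ are also solutions from $(u,z)$, so $Y\le X\le Z$ on $[u,1]$. It follows that, for each rational $t>s$, the intervals $(Y^-_t,Y^+_t)$ belonging to different starting points $x$ are disjoint. Only countably many of them can be nonempty.
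\end{proof}

Whenever the solution is unique, Theorem \ref{t.rde} (ii) shows that the scheme with zero defect converges along every sequence of partitions with vanishing mesh. The partitions may depend on the whole Brownian path.

\section{Fractional media}\label{s.6}

\begin{hyp}{(H2)}\label{h2}
Let $H\in(\frac12,1)$ and $\lambda\in(0,1)$. The field $W$ is centered and Gaussian, with
\[
\E\big[W(t,x)W(s,y)^\top\big]=\tfrac12\big(t^{2H}+s^{2H}-|t-s|^{2H}\big)Q(x-y).
\]
The matrix $Q(0)$ is invertible, and $\E|W(1,x)-W(1,y)|^2\le K|x-y|^{2\lambda}$.
\end{hyp}

Fix a smooth probability density $\phi$ with compact support. Let $W^n$ be the convolution of $W$ in space with $n^d\phi(n\,\cdot)$.

\begin{theorem}\label{t.fbm}
Assume Hypothesis \ref{h2} and $H(1+2\lambda)>1$. There are $\kappa>0$ and random elements $\bW$ and $\bW^n$ ($n$ large) of $\C^\kappa$, all functions of $W$, with the following properties.
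\begin{enumerate}[(i)]
\item The moments of $[\bW]$ and $[\bW^n]$ are bounded uniformly in $n$, and $\bW^n\to\bW$ locally uniformly in probability.
\item Almost surely, $\bW^n$ is equivalent to $W^n_{s,t}(x)$. If $H(1+\lambda)>1$, then $\bW$ is equivalent to $W_{s,t}(x)$.
\item If $Y^n$ solves the Young equation $dY^n=b(t,Y^n)dt+W^n(dt,Y^n)$ with $Y^n_s=x$, then $\mathrm{dist}(Y^n,\cS_{s,x}(\bW))\to0$ in probability.
\end{enumerate}
\end{theorem}

Properties (i) and (ii) determine $\bW$ up to equivalence. Indeed, two equivalent elements of $\C^\kappa$ have the same solutions. By \eqref{e.davie} they differ locally by at most $C(t-s)^{1+\kappa}$, with $C$ controlled by their norms, and this bound passes to the limit along a subsequence.

The proof rests on the sweeping effect: the large scales carry the particle quickly across the small ones, which then average out. For this effect in random velocity fields, see \cite{CGHKV,CHR}. The related averaging along a fixed irregular path is the subject of \cite{CG}.

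\subsection{Frequency bands}

Let $\mu$ be the matrix-valued spectral measure of $Q$, and let $\nu$ be its trace. Hypothesis \ref{h2} gives $\nu(|\xi|>r)\le cr^{-2\lambda}$. Choose $r_0$ such that $\mu(|\xi|\le r_0)$ is invertible. Let $A_0=\{|\xi|\le r_0\}$, and $A_j=\{2^{j-1}r_0<|\xi|\le2^jr_0\}$ for $j\geq1$. The spectral projections $V^j$ of $W$ onto the sets $A_j$ are independent, and $W=\sum_jV^j$. Each $V^j$ is smooth in space and H\"older in time of any order less than $H$. Its spatial covariance is denoted by $Q_j$.

After enlarging the probability space, we represent the $V^j$ as Mandelbrot--Van Ness integrals \cite{MV} of independent Brownian fields. Let $(\cF_v)$ be the joint filtration of these fields. Given $\cF_v$, the increments $V^j_{v,r}$ are independent Gaussian fields with covariances $c_H(r-v)^{2H}Q_j$.

The \emph{chain} started from $(s,x)$ is the sequence of paths on $[s,1]$ defined by
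\begin{equation}\label{e.chain}
X^{-1}_t=x,\qquad X^j_t=X^{j-1}_t+I^j_{s,t},\qquad I^j_{u,t}=\int_u^tV^j(dr,X^{j-1}_r).
\end{equation}
These are nonlinear Young integrals. The path $X^j$ is adapted and depends only on $V^0,\dots,V^j$.

For a function $g$ on $[u,t]$, let
\[
|g|_\cH^2=H(2H-1)\int_u^t\int_u^tg_r\overline{g_v}\,|r-v|^{2H-2}dr\,dv.
\]
Minkowski's inequality gives
\begin{equation}\label{e.mink}
\big\||g|_\cH\big\|_m\le(t-u)^H\sup_r\|g_r\|_m.
\end{equation}
Let $U,\tU$ be paths that are H\"older of order greater than $\frac12$, and let $A$ be an event. Suppose that they are jointly independent of $V^j$. Consider either of the pairs
\begin{align*}
G&=\int_u^tV^j(dr,U_r),& g^\xi_r&=e^{\ii\xi\cdot U_r};\\
G&=\one_A\int_u^t\big(V^j(dr,U_r)-V^j(dr,\tU_r)\big),& g^\xi_r&=\one_A\big(e^{\ii\xi\cdot U_r}-e^{\ii\xi\cdot\tU_r}\big).
\end{align*}
Given $(U,\tU,\one_A)$, the vector $G$ is centered and Gaussian, with second moment $\int_{A_j}|g^\xi|_\cH^2\,\nu(d\xi)$. Hence
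\begin{equation}\label{e.gauss}
\|G\|_m\le c\sqrt m\,2^{-j\lambda}\sup_{\xi\in A_j}\big\||g^\xi|_\cH\big\|_m.
\end{equation}
By \eqref{e.mink}, we obtain in the two cases respectively
\begin{equation}\label{e.crude}
\begin{aligned}
\|G\|_m&\le c\sqrt m\,2^{-j\lambda}(t-u)^H,\\
\|G\|_m&\le c\sqrt m\,2^{j(1-\lambda)}(t-u)^H\sup_r\|\one_A(U_r-\tU_r)\|_m.
\end{aligned}
\end{equation}

\subsection{Averaging along a chain}

The bounds \eqref{e.crude} ignore the oscillations of $g^\xi$, and we now improve them. Condition \eqref{e.main} says that $\lambda+1-\frac1{2H}>\frac12$, and it implies $2\lambda>1-H$. So we can fix $\epsilon\in(0,\lambda/3)$ and $\eta\in(0,\frac12)$ such that
\[
\lambda+(1-\epsilon)\Big(1-\frac1{2H}\Big)\geq\frac12+\eta,\qquad2\lambda-3\epsilon\geq1-H+\eta.
\]
For $h\in(0,1]$, put
\[
\tau_j=2^{-j(1-\epsilon)/H},\qquad a_j=h^{1/2}2^{-j(1/2+\eta)}+h^H2^{-j(1-H+\eta)}.
\]
By the choice of $\epsilon$ and $\eta$,
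\begin{equation}\label{e.aj}
2^{-j\lambda}\big(h^{1/2}\tau_j^{H-1/2}+h^H2^{-j(\lambda-3\epsilon)}\big)\le a_j.
\end{equation}
Moreover,
\begin{equation}\label{e.sums}
\sum_{i\geq j}a_i\le Ch^{1/2}2^{-j(1/2+\eta)}\ \text{ if }2^jh\le4,\qquad\sum_{2^jh\le4}2^ja_j\le Ch^\eta,\qquad\sum_{2^jh>1}a_j\le Ch^{1+\eta}.
\end{equation}

The first part of the next lemma uses a martingale decomposition of the kind familiar from stochastic sewing \cite{Le}.

\begin{lemma}\label{l.osc}
\begin{enumerate}[(i)]
\item Let $g$ be a bounded continuous adapted process on $[u,t]$, where $t-u\le h$, and let $\tau>0$. Then
\[
\big\||g|_\cH\big\|_m\le Ch^{1/2}\tau^{H-1/2}\sup_r\|g_r\|_m+h^H\sup_{\tau\le r-v\le2\tau}\big\|\E[g_r|\cF_v]\big\|_m,
\]
where $v$ and $r$ range over $[u,t]$.
\item Let $X$ be a chain started at a time $s\le v$. Let $j\geq1$, $\xi\in A_j$ and $\tau_j\le r-v\le2\tau_j$. Then $Z=\E[\exp(\ii\xi\cdot X^{j-1}_{v,r})|\cF_v]$ satisfies
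\[
\|Z\|_m\le cm\,2^{-j(\lambda-2\epsilon)},\qquad\PP\big(|Z|>2^{-j(\lambda-3\epsilon)}\big)\le c\exp(-2^{j\epsilon}/c).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $t-u\le\tau$, use \eqref{e.mink}. Otherwise, cut $[u,t]$ into at most $2h/\tau$ blocks of length $\tau$, the last one possibly shorter. The first block is covered by \eqref{e.mink}. For $r$ in a later block, let $\widehat g_r=\E[g_r|\cF_v]$, where $v$ is the left endpoint of the preceding block. By \eqref{e.mink}, $\widehat g$ contributes the second term. The restrictions of $g-\widehat g$ to the even blocks are martingale differences with values in the Hilbert space $\cH$, and so are the restrictions to the odd blocks. Each has $L^m(\Omega;\cH)$ norm at most $2\tau^H\sup_r\|g_r\|_m$. Burkholder's inequality gives the first term.

(ii) Let $G=\sum_{i<j}V^i_{v,r}(X^{i-1}_v)$. The first bound in \eqref{e.crude} gives $\|X^{i-1}_{v,v'}\|_m\le c\sqrt m\,\tau_j^H$ for $v'\in[v,r]$. The second bound, applied with the constant path $\tU=X^{i-1}_v$, then gives
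\[
|\xi|\,\|X^{j-1}_{v,r}-G\|_m\le cm\,2^j\sum_{i<j}2^{i(1-\lambda)}\tau_j^{2H}\le cm\,2^{-j(\lambda-2\epsilon)}.
\]
Given $\cF_v$, the vector $G$ is Gaussian with covariance at least $c_H\tau_j^{2H}Q_0(0)$. Since $Q_0(0)$ is invertible, $|\E[e^{\ii\xi\cdot G}|\cF_v]|\le\exp(-2^{2j\epsilon}/c)$. This proves the moment bound. The tail bound follows from Markov's inequality, with $m$ a small multiple of $2^{j\epsilon}$.
\end{proof}

The next lemma is the main estimate. The events $\Omega_j$ in its second part will allow us to compare a chain with a second one started near its random position.

\begin{lemma}\label{l.comp}
Let $X$ and $\tX$ be chains started no later than $u$, with integrals $I^j$ and $\tI^j$. Let $0\le t-u\le h$.
\begin{enumerate}[(i)]
\item For all $j\geq0$, $\|I^j_{u,t}\|_m\le Ca_j$.
\item Let $\Omega_0\supset\Omega_1\supset\cdots$ be events such that $\Omega_j$ is determined by $(X^i_u,\tX^i_u)_{i<j}$. Put $e_j=\|\one_{\Omega_j}(X^{j-1}_u-\tX^{j-1}_u)\|_{2m}$. If $2^Jh\le4$, then
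\[
\sum_{j\le J}\big\|\one_{\Omega_j}(I^j_{u,t}-\tI^j_{u,t})\big\|_m\le C\sum_{j\le J}2^ja_je_j.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $j=0$, use \eqref{e.crude}. For $j\geq1$ and $g_r=\exp(\ii\xi\cdot X^{j-1}_r)$, we have $|\E[g_r|\cF_v]|=|Z|$. Combine \eqref{e.gauss}, Lemma \ref{l.osc} with $\tau=\tau_j$, and \eqref{e.aj}.

(ii) For $u\le v\le r\le t$, put
\[
D^j_r=\one_{\Omega_j}(X^{j-1}_r-\tX^{j-1}_r),\qquad T^j_{v,r}=\one_{\Omega_j}(I^j_{v,r}-\tI^j_{v,r}),\qquad d_j=e_j+\sup_r\|D^j_r\|_m.
\]
Since the events decrease, $|D^j_{v,r}|\le\sum_{i<j}|T^i_{v,r}|$. So \eqref{e.crude} gives
\begin{equation}\label{e.c1}
\|D^j_{v,r}\|_m\le C(r-v)^H\sum_{i<j}2^{i(1-\lambda)}d_i.
\end{equation}
In the same way, $p_j=\sup_r\|D^j_r\|_{2m}$ satisfies $p_j\le e_j+C\sum_{i<j}2^ip_i$. By induction,
\begin{equation}\label{e.c2}
p_j\le2^{C(j+1)^2}\sum_{i\le j}e_i.
\end{equation}

Let $j\geq1$, $\xi\in A_j$ and $g_r=\one_{\Omega_j}(\exp(\ii\xi\cdot X^{j-1}_r)-\exp(\ii\xi\cdot\tX^{j-1}_r))$. Then
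\[
|g_r|\le|\xi|\,|D^j_r|,\qquad\big|g_r-g_v\exp(\ii\xi\cdot X^{j-1}_{v,r})\big|\le|\xi|\,|D^j_{v,r}|.
\]
For $\tau_j\le r-v\le2\tau_j$, it follows that
\[
\big\|\E[g_r|\cF_v]\big\|_m\le C2^j\big(\|ZD^j_v\|_m+\|D^j_{v,r}\|_m\big).
\]
We have $|Z|\le1$, and the tail bound in Lemma \ref{l.osc} (ii) decays faster than any power of the factor in \eqref{e.c2} grows. By H\"older's inequality,
\[
\|ZD^j_v\|_m\le2^{-j(\lambda-3\epsilon)}d_j+C2^{-j}\sum_{i\le j}e_i.
\]
We also use \eqref{e.c1} and the identity $2^j\tau_j^H=2^{j\epsilon}$. Then \eqref{e.gauss}, Lemma \ref{l.osc} (i) and \eqref{e.aj} yield
\[
\sup_r\|T^j_{u,r}\|_m\le C2^ja_jd_j+Ch^H2^{-j(\lambda-\epsilon)}\sum_{i\le j}2^{i(1-\lambda)}d_i.
\]
For $j=0$, this inequality follows from \eqref{e.crude}.

Let $S_n=\sum_{j\le n}\sup_r\|T^j_{u,r}\|_m$, with $S_{-1}=0$. Sum the last inequality over $j\le n$ and exchange the order of summation. Since $h^H2^{-i(2\lambda-\epsilon)}\le a_i$ and $d_j\le2e_j+S_{j-1}$, we get
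\[
S_n\le C\sum_{j\le n}2^ja_jd_j\le C\sum_{j\le n}2^ja_j(e_j+S_{j-1}).
\]
By \eqref{e.sums}, $\sum_{j\le J}2^ja_j\le C$. The discrete Gronwall lemma completes the proof.
\end{proof}

\subsection{Construction of the nonlinear rough path}

\begin{proof}[Proof of Theorem \ref{t.fbm}]
Let $\chi(r)=\min\{1,(2-r)_+\}$. Using the chain started from $(s,x)$, define
\[
F_{s,t}(x)=\sum_{j\geq0}F^j_{s,t}(x),\qquad F^j_{s,t}(x)=\chi\big(2^j(t-s)\big)I^j_{s,t}.
\]

\emph{Step 1: condition (K1).} By \eqref{e.crude}, $F^j=O_m(2^{-j\lambda})$. We claim that, with $\delta$ as in (K1),
\[
F^j_{s,t}(x)-F^j_{s',t'}(x')=O_m(2^j\delta^H).
\]
This is clear if $\delta>2^{-j}$, or if both cutoffs vanish. Otherwise the four times lie in an interval of length $h=\min\{1,2^{2-j}\}$, and the cutoffs differ by at most $2^j\delta$. Say $s\le s'$, and let $\tX$ be the chain started from $(s',x')$. If $s'>t$, both time intervals have length at most $\delta$, and \eqref{e.crude} applies. If $s'\le t$, then \eqref{e.crude} gives
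\[
I^j_{s,t}-\tI^j_{s',t'}=I^j_{s',t}-\tI^j_{s',t}+O_m(\delta^H).
\]
Apply Lemma \ref{l.comp} (ii) with $u=s'$, $J=j$ and $\Omega_i=\Omega$. Since $e_i\le C\delta^H$, the claim follows. Summing $\min\{2^{-j\lambda},2^j\delta^H\}$ over $j$ gives (K1) with exponent $H\lambda/(1+\lambda)$.

\emph{Step 2: condition (K2).} Let $h=t-s>0$ and $\rho\geq h$. Let $J$ be the largest integer with $2^Jh\le1$. Let $X$ and $\tX$ be the chains started from $(s,x)$ and $(u,y)$. For $j\le J$ all the cutoffs equal one. By Lemma \ref{l.comp} (i) and \eqref{e.sums},
\begin{equation}\label{e.k2}
F_{s,t}(x)-F_{s,u}(x)-F_{u,t}(y)=\sum_{j\le J}(I^j_{u,t}-\tI^j_{u,t})+O_m(h^{1+\eta}).
\end{equation}
Put $\zeta=x+F_{s,u}(x)$. For $0\le j\le J$ we have $|\zeta-X^{j-1}_u|\le\sum_{i\geq j}|I^i_{s,u}|$. We bound this sum by \eqref{e.crude}, and also by Lemma \ref{l.comp} (i), and take a weighted geometric mean. This gives
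\[
\|\zeta-X^{j-1}_u\|_m\le C\min\{h^H,h^{1/2}2^{-j(1/2+\eta)}\}\le Ch^{1/2+2\eta'}2^{-j/2},\qquad\eta'=\frac{\eta(H-\frac12)}{1+2\eta}.
\]
Define
\[
\Omega_j=\big\{|X^{i-1}_u-y|\le\rho+h^{1/2+\eta'}2^{-i/2}\ \text{ for all }0\le i\le j\big\}.
\]
By Markov's inequality, the event $\{|y-\zeta|\le\rho\}\setminus\Omega_J$ has probability $O(h^k)$ for every $k$. Its contribution to (K2) is therefore $O(h^2)$. On $\Omega_J$ we apply Lemma \ref{l.comp} (ii), noting that $\tX^i_u=y$. It bounds the $L^m$ norm of the sum in \eqref{e.k2} on that event by
\[
C\sum_{j\le J}h^{1/2}2^{j(1/2-\eta)}\big(\rho+h^{1/2+\eta'}2^{-j/2}\big)\le Ch^\eta\rho+Ch^{1+\eta'}.
\]
This proves (K2). Proposition \ref{p.crit} now provides $\bW$.

\emph{Step 3: approximation.} The spectral measure of $W^n$ is $|\widehat\phi(\xi/n)|^2\mu(d\xi)$. So, for large $n$, all the estimates above hold for $W^n$, with the same sets $A_j$ and with constants independent of $n$. This gives $\bW^n$. By induction on $j$, using \eqref{e.crude} and dominated convergence, the integrals \eqref{e.chain} for $W^n$ converge in $L^2$ to those for $W$. For fixed $s<t$, only finitely many of them enter $F_{s,t}(x)$. Remark \ref{r.eq} (ii) then gives (i).

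By \eqref{e.crude}, $I^j_{s,t}-V^j_{s,t}(x)=O_m(2^{-j\lambda}h^H\min\{1,2^jh^H\})$. The terms with $2^jh>1$ contribute $O_m(h^{H+\lambda})$ to both $F_{s,t}(x)$ and $W_{s,t}(x)$. Hence
\[
F_{s,t}(x)-W_{s,t}(x)=O_m\big(h^{H(1+\lambda)}\big).
\]
For $W^n$ with $n$ fixed, this holds with any $\lambda<1$. Remark \ref{r.eq} (i) gives (ii). By Young's estimate and (ii), $Y^n\in\cS_{s,x}(\bW^n)$. So (iii) follows from Corollary \ref{c.stab}.
\end{proof}

\section{Optimality}\label{s.7}

By Theorem \ref{t.rde}, the noise, the starting point and $\|b\|_\infty$ determine a finite bound for all solutions. We now show that no bound of this kind exists below our thresholds. This rules out every pathwise theory that has such a bound and contains the classical solutions.

\subsection{Fractional media}

Under the assumptions of Theorem \ref{t.fbm}, the solutions of the mollified equations are bounded in probability, uniformly in $n$ and simultaneously for all drifts with $\|b\|_\infty\le1$.

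\begin{theorem}\label{t.opt1}
Let $H\in(\frac12,1)$, $\lambda>0$ and $H(1+2\lambda)<1$. There are a field $W$ on $\R^2$ satisfying Hypothesis \ref{h2}, and a countable family of deterministic drifts $b=b(t)$ with $|b|\le1$, with the following property. The solutions of $dY^{n,b}=b\,dt+W^n(dt,Y^{n,b})$, $Y^{n,b}_0=0$, satisfy $\sup_b|Y^{n,b}_1|\to\infty$ in probability as $n\to\infty$.
\end{theorem}

\begin{proof}
Let $\beta$, and the real and imaginary parts of $Z^0,Z^1,\dots$, be independent fractional Brownian motions with Hurst parameter $H$. The field
\[
W(t,x)=\Big(\beta_t,\ \sum_{k\geq0}2^{-k\lambda}\,\mathrm{Re}\big(e^{\ii2^kx_1}Z^k_t\big)\Big)
\]
satisfies Hypothesis \ref{h2}. Let $\psi$ be $1$-Lipschitz with $\psi_0=0$, and take $b=(\dot\psi,0)$. The first coordinate of $Y^{n,b}$ is $\beta+\psi$. As $n\to\infty$, the second coordinate at time one converges in $L^2$ to
\[
G(\psi)=\sum_k2^{-k\lambda}\,\mathrm{Re}\int_0^1e^{\ii2^k(\beta_r+\psi_r)}dZ^k_r.
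\]

For a dyadic interval $I$ of length $2^{-k}$, put $\psi^I_r=\mathrm{dist}(r,\R\setminus I)$ and $G_I=G(\psi^I)-G(0)$. For a family $\cA$ of such intervals, put $\psi^\cA=\sum_{I\in\cA}\psi^I$. Then $G(\psi^\cA)-G(0)=\sum_{I\in\cA}G_I$. Separating the positive and the negative terms, we find
\[
2\max_\cA|G(\psi^\cA)|\geq\sum_I|G_I|.
\]
It suffices to show that the right-hand side tends to infinity in probability as $k\to\infty$.

Given $\beta$, the variable $G_I$ is Gaussian with variance at least $2^{-2k\lambda}|g|_\cH^2$, where $g=e^{\ii2^k\beta}(e^{\ii2^k\psi^I}-1)$. The function $g$ is supported in $I$, and $\int|g|^2=c2^{-k}$. Since $|g|_\cH^2=c\int|\widehat g(\omega)|^2|\omega|^{1-2H}d\omega$, the Cauchy--Schwarz inequality gives
\[
\Big(\int|g|^2\Big)^2\le c\,|g|_\cH^2\iint_{\R^2}\frac{|g_r-g_v|^2}{|r-v|^{2H}}\,dr\,dv.
\]
Fix $H'\in(\frac12,H)$. Almost surely $|g_r-g_v|\le C(\beta)\min\{1,2^k|r-v|^{H'}\}$. So the double integral is at most $C(\beta)2^{-k}2^{k(2H-1)/H'}$. Hence the conditional standard deviation of $G_I$ is at least $2^{-k\theta}/C(\beta)$, where
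\[
\theta=\lambda+\frac12+\frac{2H-1}{2H'}.
\]
Since $H(1+2\lambda)<1$, we have $\theta<1$ for $H'$ close to $H$. Take $\theta'\in(\theta,1)$. Then $\PP(|G_I|<2^{-k\theta'})\to0$ uniformly in $I$. By Markov's inequality, with probability tending to one, at least half of the $2^k$ intervals satisfy $|G_I|\geq2^{-k\theta'}$. This completes the proof.
\end{proof}

\subsection{It\^o equations at the critical exponent}

Under Hypothesis \ref{h1}, Theorems \ref{t.rde} and \ref{t.bm} bound every weak solution by a finite function of $B$. This fails for $\lambda=\frac12$, even without drift. As in Girsanov's example of nonuniqueness \cite{Gi}, the solution below can wait at a zero of $\sigma$.

\begin{theorem}\label{t.opt2}
There are a bounded $\frac12$-H\"older function $\sigma:\R^3\to\R^{3\times3}$ and a weak solution $(X,B)$ of $dX=\sigma(X)dB$, $X_0=0$, such that the conditional law of $X_1$ given $B$ almost surely has unbounded support.
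\end{theorem}

\begin{proof}
Let $f(r)=\min\{\sqrt r,1\}$. For $X=(U,V)\in\mathbb C\times\R$, consider
\begin{equation}\label{e.ex}
dU=f(|U|)\frac U{|U|}\Big(dB^1+\frac\ii2dB^2\Big),\qquad dV=f(|U|)dB^3.
\end{equation}
The coefficients, set to zero at $U=0$, are bounded and $\frac12$-H\"older. Let $q(r)=f(r)^2/(8r)=\frac18\min\{1,1/r\}$, with $q(0)=\frac18$. By \cite{YW}, the equation
\begin{equation}\label{e.rad}
d\varrho=f(\varrho)dB^1+q(\varrho)dt
\end{equation}
has a unique nonnegative strong solution starting from zero. While $\varrho\le1$, the process $4\varrho$ is a squared Bessel process of dimension $\frac12$. Such a process returns to zero from every point, and its zero set has Lebesgue measure zero \cite[Chapter XI]{RY}.

\emph{Step 1: a countable family of weak solutions.} Let $\cA$ be a finite family of nonoverlapping dyadic intervals. We define a process $\varrho$ that vanishes except during episodes. An episode begins at the left endpoint of each $I\in\cA$, unless another is in progress. During it, $\varrho$ follows \eqref{e.rad}. It ends at the first zero after the midpoint of $I$. Then
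\[
d\varrho=f(\varrho)dB^1+q(\varrho)\one_{\{\varrho>0\}}dt.
\]
Both $\varrho$ and $V^\cA=\int_0^\cdot f(\varrho)dB^3$ are functions of $B$. For $\epsilon>0$, put
\[
\Theta=\frac12\int_0^\cdot\frac{f(\varrho)}{\varrho\vee\epsilon}dB^2,\qquad U^\epsilon=\varrho e^{\ii\Theta},\qquad\ell=\frac\varrho{\varrho\vee\epsilon}.
\]
It\^o's formula gives
\[
dU^\epsilon=e^{\ii\Theta}\Big[f(\varrho)dB^1+\frac\ii2\ell f(\varrho)dB^2+q(\varrho)\one_{\{\varrho>0\}}(1-\ell^2)dt\Big].
\]
So $(U^\epsilon,V^\cA)$ satisfies \eqref{e.ex} up to errors whose integrands are bounded by $\one_{\{0<\varrho<\epsilon\}}$. These errors vanish in $L^2$ as $\epsilon\to0$. The laws of $(U^\epsilon,V^\cA,B)$ are tight. The coefficients are bounded and continuous, so every limit solves the martingale problem for $(X,B)$ associated with \eqref{e.ex}. We obtain a weak solution with $V=V^\cA(B)$.

\emph{Step 2: $\sup_\cA V^\cA_1=\infty$ almost surely.} Fix $M>0$. Call a dyadic interval $I$ \emph{good} if an episode begun at its left endpoint ends within $I$, stays below $L|I|$, and contributes at least $M|I|$ to $\int f(\varrho)dB^3$. By scaling, all intervals with $L|I|\le1$ have the same probability $p$ of being good. For large $L$, the first two requirements hold with positive probability. Given $B^1$, the contribution is a nondegenerate Gaussian variable. So we can fix $L$ with $p>0$.

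Let $t\in(0,1)$ be a nondyadic point. With probability at least $p$, it lies in infinitely many good intervals. This event depends only on the increments of $B$ in an arbitrarily small neighborhood of $t$. By Blumenthal's zero-one law, it has probability one. By Fubini's theorem, the good intervals almost surely cover almost all of $[0,1]$. The maximal good intervals do not overlap, so some finite family $\cA$ of them has total length at least $\frac12$. For this family, each episode ends before the next one begins, and $V^\cA_1\geq M/2$. Since $M$ is arbitrary, the claim follows.

\emph{Step 3.} Take a convex combination of the laws from Step 1 that gives positive weight to every $\cA$. It solves the same martingale problem, so it is a weak solution of \eqref{e.ex}. The conditional law of $V_1$ given $B$ has an atom at each $V^\cA_1(B)$. By Step 2, its support is unbounded.
\end{proof}

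\end{document}
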